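# Chen's theorem with constant 2.48 and exponent 1.69

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every sufficiently large even integer $N$ has more than $2.48\,C_NN/\log^2N$ representations as a prime plus a product of at most two primes. It also has a representation $N=p+rq$ with $p,q$ prime, $r$ prime or $1$, and $r\le q^{0.69}$. The new input is an estimate for determinant equations that removes the dependence on the Ramanujan conjecture from the distribution estimates used in Goldbach's problem.

## 1. Introduction

For even $N$ put
$$C_N=\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big)\prod_{2<p\mid N}\frac{p-1}{p-2},\qquad H_N=\frac{C_NN}{\log^2N}.$$
Let $D_b(N)$ count the primes $p$ with $N-p=rq$, where $q$ is prime, $r$ is prime or $1$, and $r\le q^b$. Then $D_1(N)$ is Chen's counting function, and $D_b(N)>0$ is the statement "$1+\alpha$" of Li and Liu [LL] with $\alpha=1+b$.

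### Previous results

Bordignon, Johnston and Starichkova [BJS] proved $D_1(N)>4e^{-\gamma}10^{-4}H_N$ for $N>\exp\exp32.7$. Li and Shen [LS], using Alpöge's announced proof of the generalized Riemann hypothesis, have since obtained $D_1(N)>0$ for all even $N\ge4$. What remains is to improve the constant and the exponent. For large $N$ the following are known.

* **The constant** in $D_1(N)\ge cH_N$ is $0.67$ in [Ch], $0.899$ in [Wu], and $1.733$, later $1.9728$, in [Li]. Guo, Li, Luo, Shen and Yan obtain $2.0598$ [GLLSY, Proposition 2.2].
* **The exponent** $\alpha$ is $1.9$ in [LL]. As reported in [GLLSY], Chan obtained $1.7482$, Su $1.7381$ and Zhu $1.7085$. The record is $1.699998$ [GLLSY, Theorem 3.12], with an explicit tower-type threshold.
* **The upper bound** $D_0(N)\le cH_N$ holds with $c=6.7814$ [Lic]. The corresponding upper-sieve constant in [GLLSY] is $6.761$.

The last two exponents use a twelve-band sieve stronger than the one giving $2.0598$. By [GLLSY, Proposition 2.3], any constant $c\ge2.412$ would improve their record exponent, so $2.412$ is the appropriate benchmark for the constant.

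### The new result

**Theorem 1.** For all sufficiently large even $N$:

1. $D_1(N)>2.48\,H_N$.
2. $D_{0.69}(N)>0.007\,H_N$. In particular, $1+1.69$ holds.
3. $D_0(N)\le(20/3+o(1))H_N$.

The theorem is unconditional and uses none of the 2026 results on zeros of $L$-functions. Unlike [BJS] and [GLLSY], **I do not give a numerical threshold**. The only ineffective input is the Siegel–Walfisz theorem, so the threshold is effectively computable given the exclusion of Siegel zeros (see [Gu]).

We use Chen's original weight, and the gain comes from distribution estimates. For the residue class $N$, Lichtman's estimates [Lic] lose a factor $N^{7/64}$, the Kim–Sarnak bound for a Hecke eigenvalue at $N$. We put the dependence on $N$ into a Poincaré series whose norm is controlled by Weil's bound. The complementary factor is a fourth moment, which we estimate on average over the level. This is Proposition 2.

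The dispersion argument follows Bombieri–Friedlander–Iwaniec [BFI] and Maynard [Ma]. Estimating a Poincaré series in mean square comes from [DFI1], and the lattice-point treatment of the other factor is inspired by [KNS] and [GM]. For fixed residues, level $3/5$ for the upper linear sieve is due to Pascadi [Pa]. The treatment of large marked primes adapts ideas of Fouvry and Grupp [FG].

## 2. Conventions and quoted results

Write $x=N$ and $\mathcal L=\log x$. The number $\varepsilon>0$ is fixed and arbitrarily small. We write $A\lessapprox B$ for $A\ll x^{O(\varepsilon)}B$, and $A\approx B$ if also $B\lessapprox A$. *Negligible* means $O(x^{-100})$.

A function is *flat* if it is supported where each argument has absolute value $\approx1$, and its derivatives of order $k$ are $\ll_kx^{O((k+1)\varepsilon)}$. To *separate variables* in such a function means to apply Fourier or Mellin inversion and truncate at frequencies $\lessapprox1$. This costs a factor $\lessapprox1$ and a negligible error.

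We use Heath-Brown's identity, the fundamental lemma of the sieve, and the following results.

**(W) Weil's bound.** $|S(b,b;c)|\le\tau(c)(b,c)^{1/2}c^{1/2}$.

**(I) Hecke operators in mean square.** Let $P$ be smooth and compactly supported on $\Gamma_0(R)\backslash SL_2(\mathbb R)$, with mean zero. Let $T_n$ be the unitarily normalized Hecke operators and $\Omega$ the Casimir operator. Then
$$\sum_{n\le K,\ (n,R)=1}\|T_nP\|^2\ll K(KR)^\varepsilon\big(\|P\|^2+\|\Omega P\|^2\big).$$
By spectral decomposition, this is Iwaniec's bound $\sum_{n\le K}|\lambda_f(n)|^2\ll K(KR(1+|t_f|))^\varepsilon$ for Maass forms ([Iw2]; [DFI2, §19]), together with $|\lambda_f(n)|\le\tau(n)$ for holomorphic forms and Eisenstein series.

**(BV) Bombieri–Vinogradov.** For $(q,N)=1$ put
$$E(g;q)=\sum_{n\equiv N\,(q)}g(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}g(n).$$
Let $g=\alpha*\beta$ be supported below $x$, where $\alpha,\beta$ are divisor-bounded and lie in dyadic ranges above a fixed positive power of $x$. If one factor satisfies the Siegel–Walfisz condition, then
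$$\sum_{q\le x^{1/2}\mathcal L^{-B(A)}}|E(g;q)|\ll x\mathcal L^{-A}$$
[BFI, Theorem 0]. The same holds for the primes.

**(S) The linear sieve** [FI, Chapters 11–12]. Its upper and lower functions are $2e^\gamma A_\pm(s)/s$. Here $A_+=1$ for $s\le3$, $A_-=0$ for $s\le2$, and $A_\pm'(s)=A_\mp(s-1)/(s-1)$ thereafter.

## 3. A variance estimate

Let $1\le K,S\le x$ and $X=xK$. Let $M,D,L,U\ge1$ satisfy $ML=DU=X$, and put
$$J=L/D=U/M,\qquad Y=M/D,\qquad Y_*=Y+S.$$
Assume $J\ge1$. The letter $h$ denotes a nonzero integer with $h\ll K$. Call $r$ *admissible* if it is squarefree, $r\le S$ and $(r,Nh)=1$. For a flat function $F$ define
$$\Delta_h(m,d,r)=\sum_{\substack{\ell,u\\ m\ell-du=Nh}}F\Big(\frac\ell L,\frac uU\Big)\Big(1_{r\mid u}-\frac1r\Big),$$
$$\mathcal E(y)=(XJ)^{1/2}\big(Y_*+y^{1/4}\big)\big(Y_*+Y_*^{1/2}J^{2/3}\big).$$

**Proposition 2.** There are nonnegative functions $V_h\le V_h^0+V_h^1$ on pairs of admissible integers such that, for all $\gamma_r$ supported on admissible $r$,
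$$\sum_{\substack{m\approx M,\ d\approx D\\(m,d)=1}}\Big|\sum_{(r,m)=1}\gamma_r\Delta_h(m,d,r)\Big|^2\lessapprox\sum_{r,r'}|\gamma_r\gamma_{r'}|V_h(r,r').\tag{1}$$
They satisfy
$$\sum_{r,r'}V_h^0\lessapprox X+\frac{XJS}M,\qquad\sum_{(r,r')\ge G}V_h\lessapprox X+\frac{XJ}G\quad(G\ge1),\tag{2}$$
$$\sum_{r,r'}\max_hV_h^1\lessapprox\mathcal E(X),\qquad\frac1K\sum_h\sum_{r,r'}V_h^1\lessapprox\mathcal E(x).\tag{3}$$

### Step 1. The quadratic form

Put $a=Nh$ and $\phi_s=c_s/s$, where $c_s$ is the Ramanujan sum. Then $|\phi_s(u)|\le(s,u)/s$ and $1_{r\mid u}=\sum_{s\mid r}(s/r)\phi_s(u)$. We often use the bound $\sum_{s\le S}(s,u)/s\lessapprox1$ for $u\ne0$.

If $(m,dr)=1$, the solutions $(\ell,u)$ form one progression with step $(d,m)$, along which $F$ varies on the scale $J$. By Poisson summation, the terms with $1<s\le Jx^{-C\varepsilon}$ are negligible for a large constant $C$. We may therefore replace $1_{r\mid u}-1/r$ by
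$$\chi_r(u)=\sum_{s\mid r,\ s>J_1}\frac sr\phi_s(u),\qquad J_1=\max(1,Jx^{-C\varepsilon}).$$
In particular we may assume $J\lessapprox S$.

Remove the condition $(r,m)=1$ by Möbius inversion and Cauchy's inequality, at the cost of divisor factors. By positivity, extend the outer sum to all $m,d$, with a flat majorant, and to all progressions of solutions with step $(d,m)$. Opening the square gives (1), where $V_h(r,r')$ is, up to a negligible term, the absolute value of
$$\sum_j\ \sum_{m\ell-du=a}F_1\Big(\frac mM,\frac dD,\frac\ell L,\frac uU,\frac jJ\Big)\chi_r(u)\chi_{r'}(u-jm).\tag{4}$$
The function $F_1$ has the derivative bounds of a flat function. On its support the first four arguments have absolute value $\approx1$, $|j|\lessapprox J$, and $|u-jm|\approx U$.

The determinant equation has $\lessapprox X$ solutions in this range. So the terms $j=0$ contribute $\lessapprox X$ after summation over $r,r'$. We put them in $V_h^0$.

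A divisor of $u$ that is coprime to $a$ is coprime to $m$. Hence for $j\ne0$,
$$\sum_{(r,r')\ge G}|\chi_r(u)\chi_{r'}(u-jm)|\lessapprox\sum_{\substack{g\ge G\\(g,a)=1}}\frac{(g,u)(g,u-jm)}{g^2}\lessapprox\frac{(u,j)}G.$$
Summing over $j$ and the solutions proves the second bound in (2).

### Step 2. Poisson summation

Fix $m,u$ and $j\ne0$. Detect $m\mid a+du$ by additive characters and apply Poisson summation in $d$. The sum of $F_1$ over $d,\ell$ becomes
$$\frac1Y\sum_{\lambda\in\mathbb Z}F_2\Big(\frac mM,\frac uU,\frac jJ,\frac\lambda Y\Big)k_a(\lambda),\qquad k_a(\lambda)=\sum_{\substack{y\bmod m\\yu\equiv\lambda\,(m)}}e\Big(-\frac{ay}m\Big).$$
The function $F_2$ satisfies the same derivative bounds, also in the parameter $a/X$. It is negligible unless $|\lambda|\lessapprox Y$. With $g=(m,u)$,
$$k_a(\lambda)=1_{g\mid(a,\lambda)}\;g\;e\Big(-\frac{(a/g)(\lambda/g)\overline{u/g}}{m/g}\Big).\tag{5}$$

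We put the terms $\lambda=0$ in $V_h^0$. Write $k_a(0)=\sum_{f\mid(m,u)}c_f(a)$, where $|c_f(a)|\le(f,a)$. The terms with $f>Mx^{-C\varepsilon}/S$ contribute $\lessapprox XJS/M$ trivially.

For smaller $f$, the smooth sum of $\phi_s(u-jm)$ over $m\equiv0\pmod f$ is negligible unless $s\mid jf$. There are $\lessapprox1$ such $s>J_1$, and for them $\phi_s(u-jm)=\phi_s(u)$. Since $(f,a)(f,s)\le f$, their contribution is
$$\lessapprox\frac JY\sum_{f\lessapprox M}\frac{MU}{f^2}\cdot\frac f{J_1}\lessapprox X.$$
This proves the first bound in (2).

### Step 3. An inner product

The terms with $j\lambda\ne0$ define $V_h^1$. Expand $\chi_r$ into divisibility conditions and $\chi_{r'}$ into the $\phi_s$. At the cost of logarithms, it suffices to prove (3) for the sums $\Sigma_h(r,s)$ having the weight $1_{r\mid u}\phi_s(u-jm)$, where $r,s$ are admissible and $s>J_1$.

Write $r_0=(r,s)$, $s=r_0q$ and $R=rq$. By (5), only $m$ coprime to $r$ contribute, and then $\phi_{r_0}(u-jm)=\phi_{r_0}(j)$. After separating $j$ from $F_2$, the arithmetic weight is
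$$\Phi(m,u)=1_{r\mid u}\sum_{0<|j|\lessapprox J}\omega_j\phi_q(u-jm),\qquad|\omega_j|\le\frac{(j,r_0)}{r_0}.$$
For fixed $r_0$, the coefficients $\omega_j$ do not depend on $r,q,h$. Put $J_0=J/r_0$. Then
$$\sum_j|\omega_j|^2\le\sum_j|\omega_j|\lessapprox J_0,\qquad\sum_{j\equiv j'\,(c)}|\omega_j\omega_{j'}|\lessapprox J_0\Big(1+\frac{J_0}c\Big)\quad\text{if }(c,r_0)=1.\tag{6}$$

Write $\lambda=\lambda_1\lambda_2$, with $\lambda_1\mid R^\infty$ of either sign and $\lambda_2>0$ coprime to $R$. There are $\lessapprox1$ choices of $\lambda_1$. Since $(a,R)=1$, formula (5) gives $k_a(\lambda_1\lambda_2)=k_{a\lambda_1}(\lambda_2)$. Restrict to dyadic ranges $\lambda_2\asymp\Lambda$ and $q\asymp Q$, so that
$$|\lambda_1|\Lambda\lessapprox Y,\qquad J_0\lessapprox Q\ll S/r_0.$$

Let $G=SL_2(\mathbb R)$ and $\Gamma=\Gamma_0(R)$, and let $\Gamma_\infty$ be the group of integral upper unipotent matrices. Let $\mathcal M$ be the set of integer matrices of determinant $\asymp\Lambda$ coprime to $R$. The quadruples $(m,u,\lambda_2,y\bmod m)$ correspond to classes
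$$B=\begin{pmatrix}y&*\\m&u\end{pmatrix}\in\Gamma_\infty\backslash\mathcal M,\qquad\det B=\lambda_2.$$
The function $\Phi(B)=\Phi(m,u)$ is left $\Gamma$-invariant. Put
$$\widetilde B=(\det B)^{-1/2}B\,\mathrm{diag}(J^{1/2},J^{-1/2}),\qquad\mathcal X=XY/\Lambda,\qquad b=-a\lambda_1.$$
After separating $\lambda_2$, we must estimate
$$\frac1Y\sum_{B\in\Gamma_\infty\backslash\mathcal M}(\det B)^{it}\Phi(B)\psi(\widetilde B),\qquad\psi(g)=e\Big(b\frac{g_{11}}{g_{21}}\Big)w\Big(\frac{g_{21}}{\sqrt{\mathcal X}},\frac{g_{22}}{\sqrt{\mathcal X}}\Big),\tag{7}$$
with $w$ flat.

Because $|b|\lessapprox\mathcal X$, the left-invariant derivatives of $\psi$ have the same form with another flat $w$. In exponential coordinates at the identity, take a kernel $k\lessapprox1$ supported in a ball of radius $x^{-C\varepsilon}$, with integral $1$ and sufficiently many vanishing moments. Taylor's theorem lets us replace $\psi(g)$ in (7) by $\int\psi(gg')k(g')\,dg'$, with negligible error. Unfolding turns (7) into $Y^{-1}\int_{\Gamma\backslash G}P\Theta$, where
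$$P(g)=P_{b,\mathcal X}(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\psi(\gamma g),\qquad\Theta(g)=\sum_{B\in\mathcal M}(\det B)^{it}\Phi(B)k(\widetilde B^{-1}g).$$
The function $\Theta$ does not depend on $h$ or $\lambda_1$.

### Step 4. The norm of $P$

In the coordinates $(g_{11}/g_{21},g_{21},g_{22})$, Haar measure is Lebesgue measure. Unfolding $\|P\|^2$ and using the Bruhat decomposition gives
$$\|P\|^2\lessapprox\mathcal X+\sum_{\substack{c\ne0\\R\mid c}}|S(b,b;|c|)|\int_G|\psi(\sigma_cg)\psi(g)|\,dg,\qquad\sigma_c=\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}.$$
The bottom row of $\sigma_cg$ is $c(g_{11},g_{12})$. On the support of the integrand we therefore have $|c|\lessapprox\mathcal X$ and $|g_{11}/g_{21}|\lessapprox1/|c|$. The integral is $\lessapprox\mathcal X/|c|$, and (W) yields
$$\|P_{b,\mathcal X}\|^2\lessapprox\mathcal X\big(1+(b,R)^{1/2}\mathcal X^{1/2}/R\big).\tag{8}$$
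Since $(b,R)\le|\lambda_1|\lessapprox Y/\Lambda$,
$$\max_h\|P\|^2\lessapprox X(Y/\Lambda)^2\big(1+X^{1/2}/R\big).\tag{9}$$

For the average over $h$, fix the sign of $h$ and a range $|h|\asymp K_1\ll K$. Put $b_0=N|\lambda_1|$ and $c_0=\mathcal X/(b_0K_1)$. The weight $w$ depends smoothly on $h/K_1$. After separating this variable, we may assume that $P$ is a bounded multiple of $\mathcal X^{1/2}P^*_{b_0|h|}$, where
$$P_n^*=(c_0n)^{-1/2}P_{\pm n,\,c_0n}$$
is formed with one fixed $w$.

These functions have mean zero and satisfy the usual Hecke relation $T_mP_n^*=\sum_{f\mid(m,n)}P^*_{mn/f^2}$ for $(m,R)=1$. Hence
$$P^*_{b_0|h|}=\sum_{f\mid(b_0,h)}\mu(f)\,T_{|h|/f}P^*_{b_0/f}.$$
Apply (I), and then apply (8) to $P^*_{b_0/f}$ and $\Omega P^*_{b_0/f}$, whose scale is at most $\mathcal X/K_1$. This gives
$$\frac1K\sum_h\|P\|^2\lessapprox X(Y/\Lambda)^2\big(1+x^{1/2}/R\big).\tag{10}$$

### Step 5. The norm of $\Theta$

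We claim that, for fixed $r_0,Q,\Lambda$,
$$\sum_{r,q}\|\Theta\|^2\lessapprox\Lambda^2J_0\big(Y_*^2+Y_*J^{4/3}\big).\tag{11}$$

Open the square and unfold. This gives a sum over pairs $(B,B')$ modulo $\Gamma$. Put $Z=\mathrm{adj}(B)B'$. The support of $k$ forces
$$Z_{11},Z_{22}\asymp\Lambda,\qquad Z_{12}\ll\Lambda J,\qquad Z_{21}\ll\Lambda/J.$$
Modulo $SL_2(\mathbb Z)$, a pair with given $Z$ is determined by the lattice $\mathbb Z^2B'\supset\mathbb Z^2Z$. There are $\lessapprox g(Z)$ such lattices, where $g(Z)$ is the gcd of the entries of $Z$.

As the pair runs through one $SL_2(\mathbb Z)$-orbit modulo $\Gamma$, the bottom row $\xi$ of $B$ runs once through $\mathbb P^1(\mathbb Z/R)$. The bottom row of $B'$ is a unit multiple of $\xi Z$. So we need $\sum_\xi\Phi(\xi)\overline{\Phi(\xi Z)}$.

Modulo $r$, only $\xi=(1:0)$ contributes, giving the condition $r\mid Z_{12}$. For $p\mid q$ the local sum is
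$$\sum_{\xi\in\mathbb P^1(\mathbb F_p)}\Big(1_{\xi=(1:j)}-\frac1p\Big)\Big(1_{\xi Z=(1:j')}-\frac1p\Big)=\phi_p(Z[j,j'])+\frac1{p^2},$$
where
$$Z[j,j']=Z_{12}+jZ_{22}-j'Z_{11}-jj'Z_{21}.$$
Put $\tilde\phi_q=\sum_{q_1q_2=q}q_2^{-2}\phi_{q_1}$, so that $|\tilde\phi_q(n)|\le(q,n)/q$. We obtain
$$\|\Theta\|^2=\sum_{\substack{Z:\ r\mid Z_{12}\\(\det Z,rq)=1}}n(Z)\sum_{j,j'}\omega_j\overline{\omega_{j'}}\,\tilde\phi_q(Z[j,j']),\tag{12}$$
where $n(Z)\lessapprox g(Z)$ is independent of $r$ and $q$.

Now sum over $r,q$. Estimated trivially, the sum over $r$ costs $\lessapprox1$ unless $Z_{12}=0$, when it costs $S$. The same is true of the sum over $q$ and the condition $Z[j,j']=0$. There are three cases.

*Exactly one of $Z_{12}$ and $Z[j,j']$ vanishes.* Then $Z_{12}$ is determined by the other variables. The contribution is
$$\lessapprox SJ_0^2\Lambda^2(1+\Lambda/J)\lessapprox\Lambda^2J_0Y_*^2.$$

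*Both vanish.* Then $j(Z_{22}-j'Z_{21})=j'Z_{11}\ne0$, so $j',Z_{11},Z_{21}$ leave $\lessapprox1$ choices for $j,Z_{22}$. The contribution is
$$\lessapprox S^2J_0\sum_{g\ll\Lambda}g\cdot\frac\Lambda g\Big(1+\frac\Lambda{gJ}\Big)\lessapprox\Lambda^2J_0Y_*^2.$$

*Neither vanishes.* Here we keep the sum over $q$ inside the absolute value. Let $J_2\approx J$ bound all differences $|j-j'|$. Put $Y_1=x^{C\varepsilon}Y_*$ and $L_0=x^\varepsilon Y_1J_2$, with $C$ large. Let $\Psi$ be a fixed smooth compactly supported function equal to $1$ on $[-1,1]$. Define
$$u_f(n)=1_{n\ne0}\Psi(n/L_0)\sum_{f\mid q}\tilde\phi_q(n),\qquad U_f(Z)=\sum_{j,j'}\omega_j\overline{\omega_{j'}}\,u_f(Z[j,j']),$$
where $q\asymp Q$ is squarefree and coprime to $r_0$.

Remove the condition $(q,r\det Z)=1$ by Möbius inversion. This involves only the $\lessapprox1$ divisors $f$ of $Z_{12}\det Z$. The contribution of this case is therefore
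$$\lessapprox\sum_{Z_{12}\ne0}g(Z)\Big(\sum_f|U_f(Z)|^2\Big)^{1/2}.\tag{13}$$
Step 6 shows that, for each fixed $Z_{21}$,
$$\sum_f\sum_{Z_{11},Z_{12},Z_{22}}|U_f(Z)|^2\lessapprox Y_*^3JJ_0^2.\tag{14}$$
For fixed $Z_{21}$ we also have $\sum_{Z_{12}\ne0}g(Z)^2\lessapprox\Lambda^3J$. By Cauchy's inequality, each $Z_{21}$ contributes $\lessapprox\Lambda^{3/2}Y_*^{3/2}JJ_0$ to (13).

The $O(\Lambda/J)$ nonzero values of $Z_{21}$ thus contribute $\lessapprox\Lambda^2J_0Y_*^2$. For $Z_{21}=0$ we also have the trivial bound $\Lambda^3J^2J_0$, and
$$\min\big(\Lambda^{3/2}Y_*^{3/2}J,\ \Lambda^3J^2\big)\le\Lambda^2Y_*J^{4/3}.$$
This proves (11), subject to (14).

### Step 6. Proof of (14)

Apply Parseval's identity in $Z_{12}$. Majorize the ranges of $Z_{11}$ and $Z_{22}$ by nonnegative functions whose Fourier transforms are supported in $[-1/Y_1,1/Y_1]$. The left side of (14) is then
$$\ll Y_1^2\int_0^1\sum_f|\hat u_f(\theta)|^2\,\mathcal W(\theta)^2\,d\theta,\qquad\mathcal W(\theta)=\sum_{\|(j-j')\theta\|\le1/Y_1}|\omega_j\omega_{j'}|.$$
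It suffices to show that the integral is $\lessapprox L_0J_0^2$.

Let $\mathfrak M$ be the set of $\theta$ with $\|n\theta\|\le1/Y_1$ for some $1\le n\le J_2$. Outside $\mathfrak M$ we have $\mathcal W\lessapprox J_0$. Also $\sum_f\|u_f\|_2^2\lessapprox L_0$ by the divisor bound. So this part is acceptable.

On $\mathfrak M$, since $Y_1>2J_2$, there is a unique reduced fraction $c'/c$ with $c\le J_2$ such that $\theta=c'/c+\beta$ and $|\beta|\le1/(cY_1)$. Every $n$ as above is a multiple of $c$ and satisfies $n|\beta|\le1/Y_1$. Hence
$$\mathcal W(\theta)\lessapprox\frac{J_0}c\min\Big(J,\frac1{Y_1|\beta|}\Big),\qquad\int_{\mathfrak M}\mathcal W^2\lessapprox\frac{J_0^2J}{Y_1}.\tag{15}$$

Expand each $\phi_{q_1}$ into additive characters. Every resulting frequency other than $c'/c$ is at distance $\gg1/(cS)\gg x^\varepsilon/L_0$ from $\theta$, and so is negligible. The frequency $c'/c$ occurs only for $q_1=c$. Accounting for the omitted term $n=0$, we get
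$$\sum_f|\hat u_f(\theta)|\lessapprox Q+1_{c\ll Q,\ (c,r_0)=1}\,\frac{L_0}{Q}\,(1+L_0|\beta|)^{-2}.$$
By (15), the first term contributes $\lessapprox Q^2J_0^2J/Y_1\lessapprox L_0J_0^2$. By (6) and $J_0\lessapprox Q$, the second contributes
$$\lessapprox\sum_{c\ll Q}c\,\frac{L_0}{Q^2}\,J_0^2\Big(1+\frac{J_0}c\Big)^2\lessapprox L_0J_0^2.$$
This proves (14).

### Step 7. Conclusion

For fixed $r_0$ we have $\sum_{r,q}(1+y^{1/2}/(rq))\lessapprox(S^2+y^{1/2})/r_0$. Combine this with (9), (11) and Cauchy's inequality:
$$\sum_{r,q}\max_hY^{-1}\|P\|\,\|\Theta\|\lessapprox\mathcal E(X)/r_0.$$
With (10) in place of (9), the average over $h$ is $\lessapprox\mathcal E(x)/r_0$. Summing over $r_0\le S$ proves (3). ∎

## 4. Type II and Type I estimates

Fix $\eta,\delta,B>0$ and put $z_0=x^{1/(\log\log x)^3}$. An integer is *$z$-rough* if it has no prime factor below $z$.

In this section $g=\alpha*\beta$, where $\alpha_k$ is divisor-bounded and $\beta_n\ll\mathcal L$. They are supported on intervals $k\asymp M_0$ and $n\asymp x^\nu$, throughout which
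$$N\mathcal L^{-B}\le kn\le N-N\mathcal L^{-B}.$$
The sequences $\gamma_i$ are bounded and supported on integers $q_i\asymp x^{\sigma_i}$ coprime to $N$.

We use the following observation freely. Changing $g$ by a divisor-bounded sequence of $\ell^1$-norm $\ll x\mathcal L^{-A}$ changes $\sum_{q\le x}|E(g;q)|$ by $\ll x\mathcal L^{-A/2+O(1)}$. This follows from Cauchy's inequality and the moments of the divisor function.

**Proposition 3 (Type II).** Suppose $\beta$ satisfies the Siegel–Walfisz condition and is supported on $z_0$-rough integers. Suppose $\gamma_1,\gamma_2$ are supported on squarefree $x^\eta$-rough integers. Put
$$\kappa=\nu-\sigma_0,\qquad v=\nu+\sigma_1+\sigma_2.$$
Assume one of the following:

* **(a)** $\tau=\sigma_2$ and $\tau\ge2v-1+\delta$.
* **(b)** $\tau=\nu+\sigma_2$, $\ \tau\ge2v-1+\kappa+\delta$, $\ \tau+2v+\kappa/2\le3/2-\delta$, and $\nu\ge2\kappa+\delta$.

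Assume also $\kappa\ge\delta$, $\tau\le2/7$ and $3\tau+2v\le2-\delta$. Then for every $A$,
$$\sum_q(\gamma_0*\gamma_1*\gamma_2)(q)E(g;q)\ll x\mathcal L^{-A}.$$

In case (a), the two main conditions read
$$2(\nu+\sigma_1)+\sigma_2\le1-\delta,\qquad2(\nu+\sigma_1)+5\sigma_2\le2-\delta.\tag{16}$$

*Proof.* By (BV), we may assume that $\sigma=\sigma_0+\sigma_1+\sigma_2=v-\kappa$ is at least $1/2-o(1)$. The hypotheses imply $\nu+\sigma\le1-\delta$ and $\sigma_0\le1/2-\delta$, after decreasing $\delta$ if necessary.

Write $q=q_1q_2$, $Q_0=x^{\sigma_0}$, $K=x^\kappa$ and $X=xK$. By (BV) for the moduli $q_0$ and the roughness of $q$, we may replace $E(g;q_0q)$ by
$$\sum_{kn\equiv N\,(q_0)}\alpha_k\beta_n\big(1_{q_0q\mid N-kn}-1/q\big).$$
We may also assume that $n$ is squarefree and coprime to $N$.

**The first application of Cauchy's inequality.** Apply it in $(q_0,k)$. These variables determine a reduced class for $n$ modulo $q_0$. Extend the sum to all $q_0$, $k$ and compatible reduced classes, with flat majorants $\psi_0(q_0/Q_0)$ and $\psi_1(k/M_0)$. Choose $\psi_1$ so that $N-kn\approx N$ still holds. It suffices to show that
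$$\mathcal S=\sum\psi_0\psi_1\,\beta_n\overline{\beta_{n'}}\,\gamma_q\overline{\gamma_{q'}}\Big(1_{q_0q\mid N-kn}-\frac1q\Big)\Big(1_{q_0q'\mid N-kn'}-\frac1{q'}\Big)\ll X\mathcal L^{-A}.$$
Here $\gamma=\gamma_1*\gamma_2$, $(n,q_0)=1$, $kn\equiv N\pmod{q_0}$ and $n-n'=q_0h$, so $h\ll K$.

**Removing common factors.** By roughness, the sums over $q$ and $q'$ are $O(1)$ even with absolute values.

* The terms $h=0$ contribute $\lessapprox x$.
* A common prime of $n,n'$ divides $h$. These terms contribute $\ll X\mathcal L^{O(1)}/z_0$.
* For fixed $n\ne n'$, only $O(1)$ primes $p\ge x^\eta$ divide $nn'(n-n')$. Summing over $k$ shows that the terms in which such a prime divides $qq'$ contribute $\lessapprox Xx^{-\eta}$.
* If both divisibility conditions hold, a common prime of $q,q'$ divides $n-n'$. In the other three terms of the product, the condition $(q,q')>1$ saves $x^{-\eta}$ directly.

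Put $r=q_2$ in case (a) and $r=n'q_2$ in case (b). We may thus restrict to $h\ne0$, $(nq',n'q)=1$, and $r$ squarefree and coprime to $h$.

**The determinant equation.** Since $\nu+\sigma\le1-\delta$, Poisson summation in $k$ evaluates each of the three terms containing at most one indicator. Together they give $-M_0\hat\psi_1(0)/(q_0qq')$.

In the remaining term write $N-kn=q_0qe$ and $N-kn'=q_0q'\ell$. As $(n,n')=1$, the values of $k$ correspond bijectively to the solutions of
$$nq'\ell-n'qe=Nh.$$
Put $m=nq'$, $dr=n'q$ and $u=re$. The equation becomes $m\ell-du=Nh$ with $r\mid u$. In the notation of §3,
$$M=x^v,\qquad S\asymp Y\asymp x^\tau,\qquad J\asymp x^{\tau+\kappa+1-2v}\ge x^\delta.$$
The weight is $\psi_1((N-q_0q'\ell)/(n'M_0))$, on whose support $\ell\approx L$ and $u\approx U$.

Replacing $1_{r\mid u}$ by $1/r$ gives $M_0\hat\psi_1(0)/(q_0qq')$, by Poisson summation again. Hence the complete sum over $k$ has the form $\Delta_h(m,d,r)$, up to a negligible error. Separate $\ell,q_0,q',n'$ in $\psi_0\psi_1$. For fixed $h$, an additive character of $q_0=(n-n')/h$ factors into functions of $n$ and $n'$. So we may take $F$ independent of $h$ and of the remaining variables.

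**The second application of Cauchy's inequality.** Let $\mathcal S'$ be the resulting sum. Recall that $MD=X/J$.

In case (a), keep only $q_2$ inside. The outer variables satisfy $h\mid n-n'$, so there are $\lessapprox MD$ outer tuples in total. Proposition 2 gives
$$\Big|\frac{\mathcal S'}X\Big|^2\lessapprox\frac KJ+\frac{KS}M+\frac{K\mathcal E(x)}{XJ}.$$

In case (b), keep $(n',q_2)$ inside. There are $\lessapprox KMD$ outer tuples. The inner variable $n'$ lies in one class modulo $h$, and we sum (1) over all classes. Two inner pairs with the same $n'$ have $(r,r')\gg x^\nu$, so the second bound in (2) applies. Two distinct values of $n'$ are congruent modulo only $\lessapprox1$ values of $h$, so the first bound in (3) applies. Thus
$$\Big|\frac{\mathcal S'}X\Big|^2\lessapprox\frac{K^2}J+\frac{K^2S}M+\frac{K^2}{x^\nu}+\frac{K\mathcal E(X)}{XJ}.$$

**The exponents.** Let $\kappa'=0$ in case (a) and $\kappa'=\kappa$ in case (b). Since $\sigma\ge1/2-o(1)$, we have $2\kappa+\kappa'\le\tau\le2/7$. The terms not involving $\mathcal E$ therefore save a power of $x$. The square of the term involving $\mathcal E$ is bounded by four powers of $x$, with exponents
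$$3\tau+2v-2,\qquad\tau+2v+\tfrac{\kappa'}2-\tfrac32,\qquad\tfrac23(5\tau+\kappa-1-\sigma),\qquad\tfrac16(8\tau+4\kappa+3\kappa'-1-4\sigma).$$
Each is bounded above by a negative constant:

* The first is so by hypothesis.
* The second is so by hypothesis in case (b), and by averaging the inequalities (16) in case (a).
* For the third, $5\tau+\kappa-1-\sigma=\frac12(3\tau+2v-2)+(\frac72\tau-2\sigma)$.
* For the fourth, $8\tau+4\kappa+3\kappa'\le31\tau/3\le62/21<3$. ∎

**Proposition 4 (Type I).** Suppose $\beta_n$ is a flat function of $n/x^\nu$ and $\gamma_2$ is supported on squarefree integers. If
$$\tfrac14\le\sigma_1\le\nu-\delta,\qquad\sigma_2\le\tfrac14,\qquad\sigma_1+\sigma_2\le\tfrac23,\qquad5\nu+3\sigma_1\ge3+\delta,$$
then $\sum_q(\gamma_1*\gamma_2)(q)E(g;q)\ll x\mathcal L^{-A}$.

*Proof.* By Poisson summation we may replace $E(g;q_1q_2)$ by $\sum_{(k,q_1q_2)=1}\alpha_k\Delta_1(k,q_1,q_2)$. Here $K=1$, $L=x^\nu$, $D=x^{\sigma_1}$ and $S\asymp x^{\sigma_2}$. As in Step 1 we may assume $J\lessapprox S$, so $M\gtrapprox x^{1/3}$. By Cauchy's inequality and Proposition 2, the square of our sum is
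$$\lessapprox x^2\Big(\frac1J+\frac SM+\frac{\mathcal E(x)}{xJ}\Big).$$
The hypotheses give $J\ge x^\delta$, $Y_*^4\ll x^{1-\delta}J$ and $Y_*\ll x^{3/10}$. Together with $J\lessapprox x^{1/4}$, these show that every term saves a power of $x$. ∎

## 5. Distribution to sieve moduli

### Factorizing the moduli

We use the following *greedy principle*. Suppose a list satisfies $y_1+\dots+y_{j-1}+2y_j\le C_1+C_2$ for every $j$, where $C_1,C_2\ge0$. Then it splits into two parts with sums at most $C_1$ and $C_2$, since at each step one of the two bins has room.

**Lemma 5.** Let $6\ge y_1\ge y_2\ge\dots>0$ be a finite list. Suppose that $y_1+\dots+y_{j-1}+3y_j\le18$ holds either

* (i) for all odd $j$; or
* (ii) for all even $j$, and in addition $y_2\le10/3$.

Then for every $0\le n\le10$ the list splits into three parts whose sums satisfy
$$s_0\le n,\qquad s_2\le8,\qquad n+s_1\le12,\qquad n+s_1+s_2\le18.\tag{17}$$

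*Proof.* In both cases $y_1+\dots+y_{j-1}+2y_j\le18$ for all $j$.

An item $y\le2$ can always be added once the earlier items are placed. If it does not fit in part $0$, then $n+s_1+s_2+y\le18$. Put it in part $2$ if $s_2\le6$, and in part $1$ otherwise.

So assume there are $k$ items, all exceeding $2$. We choose part $2$, denoted $T$, with $s_2\le8$. We then place the other items greedily in two bins, one of capacity $n$, with total capacity $18-\max(s_2,6)$. If $s_2\ge6$, the items following the last member of $T$ fit automatically.

*Case (i).*

* If $k\le3$, or if $k=4$ and $y_2+y_3+2y_4\le12$, take $T=\{y_1\}$. This works because $y_2+2y_3\le\frac23(y_1+y_2+3y_3)\le12$.
* Otherwise, if $k=4$, then $6<y_2+y_4<8$. Take $T=\{y_2,y_4\}$. This works unless $y_1$ fits in neither bin. In that event $y_3+y_4\le18-y_1-y_2-y_4<n<6$, and we use the parts $\{y_3,y_4\},\{y_2\},\{y_1\}$.
* If $k\ge5$, take $T=\{y_3,y_4,y_5\}$. Then $12<2s_2\le18-y_5<16$. The remaining capacity is at least $y_1+y_2+2y_5$. This exceeds $2y_1$ and $y_1+2y_2$, because $y_1\le6$ and $y_2<4$.

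*Case (ii).*

* If $k\le4$, take $T=\{y_1\}$. Here $y_2+2y_3\le10$ and $y_2+y_3+2y_4\le\frac23\cdot18$.
* If $k\ge6$, then $6<y_1+y_2+y_3<8$. Take these three items.
* If $k=5$ and $y_1+y_2\le8$, take $T=\{y_1,y_2\}$. When $s_2<6$, the other three items are below $3$ and fit.
* If $k=5$ and $y_1+y_4\le8<y_1+y_2$, take $T=\{y_1,y_4\}$. Here $s_2>6$ and $y_2+2y_3\le10$.
* If $k=5$ and $y_1+y_4>8$, then $y_2+y_3+2y_4<10$. Take $T=\{y_2,y_3,y_4\}$. This works unless $y_1$ fits in neither bin. In that event $y_4+y_5<n<6$ and $y_2+y_3<6$, and we use the parts $\{y_4,y_5\},\{y_2,y_3\},\{y_1\}$. ∎

### The distribution theorem

Define three sets of integers below $N$, where the $p_i$ are primes:
$$\mathcal P=\{p_1\},\qquad\mathcal B=\{p_1p_2:\ p_2^{0.69}<p_1\le p_2\},$$
$$\mathcal T=\{p_1p_2p_3:\ x^{1/9}\le p_1<x^{1/3}\le p_2\le p_3\}.$$
The level left for the sieve after a marked prime of size $x^t$ will be $x^{W(t)}$, where $W$ is given by this table.

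| $t$ | $[0,\frac15]$ | $[\frac15,\frac14]$ | $[\frac14,\frac27]$ | $[\frac27,\frac7{22}]$ | $[\frac7{22},\frac13]$ |
|---|---|---|---|---|---|
| $W(t)$ | $\frac35-t$ | $\frac{1-t}2$ | $1-\frac{5t}2$ | $\frac{2-2t}5$ | $\frac{3-6t}4$ |

The total level $\vartheta=t+W(t)$ lies in $[4/7,5/8]$, and $\vartheta\le13/22$ for $t\ge3/11$.

Fix a small $\rho>0$, and let $0<\delta\le\eta\le\rho^8$. Consider a weight $\gamma$ that is the convolution of the following sequences, all supported on integers coprime to $N$:

* a bounded sequence on integers $d_0\asymp x^{t_0}$, with $t_0\le\sqrt\eta$;
* indicators of sets of *sieve primes* $\asymp x^{t_j}$, for $1\le j\le k$;
* possibly the indicator of a set of *marked primes* $\asymp x^t$. If there is no mark, put $t=0$.

Assume $t_k\ge\eta$, $t_j\ge t_{j+1}+3\delta$ for $1\le j<k$, and
$$t_1+\dots+t_{j-1}+3t_j\le W(t)-2\rho\qquad(j\text{ odd}).\tag{18}$$
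If there is a mark, assume also $t\in[\eta,\frac15-\rho]\cup[\frac15,\frac13-\rho]$ and $t_1\le\min(t,\frac19-\rho)$.

**Theorem 6.** For every $A$, we have $\sum_q\gamma(q)E(1_{\mathcal P};q)\ll x\mathcal L^{-A}$. If there is no mark, the same holds for $\mathcal B$ and $\mathcal T$.

*Proof.* Apply Heath-Brown's identity with four factors to the prime in $\mathcal P$ and to $p_2$ in $\mathcal B$, keeping all variables $z_0$-rough. It produces at most eight variables. Those exceeding $x^{1/4}$ have coefficient $1$ or $\log$.

Partition all variables smoothly into ranges of relative length $\mathcal L^{-B}$, with $B$ large. By the observation in §4, we may discard the pieces meeting a boundary, and those with product within $N\mathcal L^{-B}$ of $0$ or $N$. Call a variable *large* if its exponent is at least $\rho^2$. Large variables satisfy the Siegel–Walfisz condition.

For a variable with coefficient $1$ or $\log$, the fundamental lemma replaces $z_0$-roughness by a divisor sum of level $x^{o(1)}$. The $\ell^1$-error saves every power of $\mathcal L$. After absorbing the divisor into $\alpha$, we can use that variable in Proposition 4.

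We may assume the modulus has exponent $\sigma\ge1/2-o(1)$. Otherwise (BV) applies, or Poisson summation does if one variable exceeds $x^{1-\rho^2}$.

**The Type I range.** We first show that a variable of exponent $\nu$ can be handled if
$$\nu\ge\tfrac12-8\rho^2,\qquad\text{or}\qquad\nu>1-\vartheta\ \text{ and }\ \vartheta\le\tfrac{13}{22}.\tag{19}$$
Put $d_0$ and the mark in $q_1$. Split the sieve primes between $q_1$ and $q_2$ with capacities $1-\vartheta-\rho-t$ and $2\vartheta-1-\rho$. Then
$$\tfrac32-2\vartheta+\tfrac\rho2\le\sigma_1\le1-\vartheta-\tfrac\rho2,\qquad\sigma_2\le\tfrac14.$$
The condition $5\nu+3\sigma_1\ge3+\delta$ is immediate in the first alternative. In the second it follows from $19/2-11\vartheta\ge3$. So Proposition 4 applies.

**No mark, or $t\le\frac15-\rho$.** Suppose some variable has exponent $\nu\in[\rho^2,\frac13]$. This always holds for $\mathcal T$. Multiply the exponents of the mark and the sieve primes by $30/(1-\rho)$, and apply Lemma 5 with $n=30\nu$. Put $d_0$ in $q_0$. Then
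$$\kappa\ge\delta,\qquad\nu+\sigma_1\le\tfrac25,\qquad v\le\tfrac35-\tfrac\rho5,\qquad\sigma_2\le\tfrac4{15}.$$
These imply (16), so Proposition 3(a) applies.

If there is no such variable, the identity has produced at most two large variables for $\mathcal P$. It has produced only one for $\mathcal B$, since $x^{1/2-o(1)}\le p_2\le x^{3/5}$. The largest satisfies (19).

**Marks with $\frac15\le t\le\frac13-\rho$.** Put $w=W(t)-\rho$, so $w>1/4$. There are three cases.

*Case 1: some variable has exponent $\nu\in[\rho^2,w]$, and $t\le2/7$.* Let $q_2$ be the mark and put $d_0$ in $q_0$. Split the sieve primes between $q_0,q_1$ with capacities $\nu-\rho^3$ and $w-\nu$. Since $2W+t\le1$ and $2W+5t\le2$, the conditions (16) hold.

*Case 2: some variable has exponent $\nu\in[\rho^2,w]$, and $t>2/7$.* Here
$$5W+2t\le2,\qquad2W+3t\le\tfrac32.\tag{20}$$
Let $q_1$ be the mark. Let $q_0$ consist of $d_0$ and a set of sieve primes of maximal total exponent subject to $\sigma_0\le\nu-\delta$. The other sieve primes form $q_2$. The greedy principle gives $\nu+\sigma_2\le w$.

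If $\nu\le1-\vartheta-t$, then (16) holds and we use Proposition 3(a).

Otherwise we use Proposition 3(b). We have $\tau\le w<2/7$, $v=\tau+t$ and $\kappa\le w+t-\frac12+o(1)$. The three required inequalities involving $\tau$ and $v$ follow from the two inequalities (20) and their sum.

It remains to check $2\sigma_0\ge\nu+\delta$. If every sieve prime lies in $q_0$, then $\sigma_0=\sigma-t\ge1/6$, which suffices. If not, add the sieve primes to $d_0$ in decreasing order until one fails to fit. The first fits, because $W/3\le1-\vartheta-t$. The exponents added total at least $t_1$, which exceeds the failing exponent by at least $3\delta$. Hence $2\sigma_0\ge\nu+2\delta$.

*Case 3: every large variable has exponent exceeding $w$.* There are at most three large variables. If there are at most two, the largest satisfies (19). Suppose there are three. Then $w<1/3$, and the largest exponent satisfies $\frac13-3\rho^2\le\nu\le1-2w$.

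If $\nu>1-\vartheta$, then $t>W(t)-2\rho$. This forces $t>3/11$, so (19) holds.

If $\nu\le1-\vartheta$, put the mark and $d_0$ in $q_0$, and take $q_1=1$. Split the sieve primes between $q_0,q_2$ with capacities $\nu-t-\rho^2$ and $w+t-\nu$. Then $2\nu+\sigma_2\le1-\rho$. Moreover $5(w+t)\le3-2\rho$. For $t\le2/7$ this follows from $2w+5t\le2-2\rho$ and $3w<1$. For $t>2/7$ it follows from $\vartheta\le13/22$. Hence $2\nu+5\sigma_2\le2-\rho$ and $\sigma_2<2/7$, and Proposition 3(a) applies. ∎

## 6. Upper-bound sieves

Let $S(\mathcal C;q,z)$ count the $n\in\mathcal C$ for which $q\mid N-n$ and $N-n$ is divisible by no prime $p<z$ with $p\nmid N$. All sums over marked primes omit the divisors of $N$.

**Proposition 7.** For $\mathcal C=\mathcal P,\mathcal B,\mathcal T$,
$$S(\mathcal C;1,x^{1/5})\le\Big(\frac{20}3+o(1)\Big)\frac{C_N|\mathcal C|}{\log N}.\tag{21}$$
For fixed $0<t'<t''\le1/3$,
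$$\sum_{x^{t'}\le p<x^{t''}}S\big(\mathcal P;p,\min(p,x^{1/9})\big)\le\bigg(4\int_{t'}^{t''}A_+\Big(\frac{W(t)}{\min(t,1/9)}\Big)\frac{dt}{tW(t)}+o(1)\bigg)H_N.\tag{22}$$

*Proof.* We follow Iwaniec's construction [Iw1], treating the unmarked case as $p=1$. Marks with exponent in $(\frac15-\rho,\frac15)$ or $(\frac13-\rho,\frac13)$ contribute $O(\rho H_N)$, by (S) and (BV). For the other marks, lower the sifting limit to $z=\min(p,x^{1/9-\rho})$. In the unmarked case let $z=x^{1/5}$.

Apply Rosser's upper-bound inequality to the primes in $[x^\eta,z)$:
$$S(\mathcal C;p,z)\le\sum_d\mu(d)S(\mathcal C;pd,x^\eta),$$
where the prime factors of $d$ satisfy (18). The exponent vectors of $pd$ lie in finitely many polytopes. Cover these by cubes of side $\delta$. Call a cube *exceptional* if it meets a boundary, or contains a point at which two sieve exponents differ by less than $3\delta$.

The exceptional cubes have $\sum1/(pd)\ll_\eta\delta$. The upper-bound sieve applied to $n(N-n)$ in the progression $n\equiv N\pmod{pd}$ gives $S(\mathcal C;pd,x^\eta)\ll_\eta H_N/(pd)$. So these cubes contribute $O_\eta(\delta H_N)$, as do their expected main terms.

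On every other cube, sift the primes below $x^\eta$ with fundamental-lemma weights of level $x^{\sqrt\eta}$. Use the upper or lower weights according to the sign of $\mu(d)$. After dyadic subdivision, Theorem 6 bounds all the remainders.

Put $\Pi(z)=\prod_{p<z,\ p\nmid N}(1-1/(p-1))\sim2e^{-\gamma}C_N/\log z$. Up to a total error $O(\eta^{-3}e^{-1/\sqrt\eta}H_N)$, the main term for each $p$ is
$$\frac{|\mathcal C|}{\varphi(p)}\,\Pi(x^\eta)\sum_d\frac{\mu(d)}{\varphi(d)}.$$
With $w=W(t)-2\rho$, the linear sieve (S) bounds this by
$$\frac{|\mathcal C|}{\varphi(p)}\cdot\frac{4C_N}{w\log x}\Big(A_+\Big(\frac{w\log x}{\log z}\Big)+o(1)\Big).$$
Sum over $p$. Then let $N\to\infty$, $\delta\to0$, $\eta\to0$ and $\rho\to0$, in that order. ∎

## 7. Proof of Theorem 1

Part 3 follows from (21) with $\mathcal C=\mathcal P$.

### Chen's inequality

Put $z=x^{1/9}$. For a squarefree $z$-rough integer $m<N$, the weight
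$$1-\tfrac12\#\{p\mid m:\ p<x^{1/3}\}-\tfrac12\,1_{\mathcal T}(m)$$
is at most $1$, and is at most $0$ if $m$ has three or more prime factors. Apply this with $N-m$ prime, and switch variables in the last term. This gives
$$D_1(N)\ge S(\mathcal P;1,z)-\frac12\sum_{z\le p<x^{1/3}}S(\mathcal P;p,z)-\frac12S(\mathcal T;1,x^{1/5})-o(H_N).$$

For the first term, use Buchstab's identity
$$S(\mathcal P;1,z)=S(\mathcal P;1,x^\zeta)-\sum_{x^\zeta\le p<z}S(\mathcal P;p,p).$$
By (S), (BV), (22) and the differential equation for $A_-$, this is at least
$$\Big(8A_-\big(\tfrac1{2\zeta}\big)-\tfrac{20}3A_-\big(\tfrac3{5\zeta}\big)+\tfrac{20}3A_-\big(\tfrac{27}5\big)-o(1)\Big)H_N.$$
The first two terms cancel as $\zeta\to0$, because $2e^\gamma A_-(s)/s=1+O(e^{-s})$.

The prime number theorem gives
$$|\mathcal T|\sim\frac{IN}{\log N},\qquad I=\int_{1/9}^{1/3}\frac{\log(2-3t)}{t(1-t)}\,dt.$$
Proposition 7 therefore yields $D_1(N)\ge(2\mathcal J-o(1))H_N$, where
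$$\mathcal J=\frac{10}3A_-\Big(\frac{27}5\Big)-\int_{1/9}^{1/3}\frac{A_+(9W(t))}{tW(t)}\,dt-\frac53I.$$

### The numerical bound

For $3\le s\le4.4$ put
$$c(s)=A_+(s)-1=\int_3^s\frac{\log(y-2)}{y-1}\,dy.$$
Then $A_-(27/5)=\log(22/5)+\int_3^{4.4}c(s)\,ds/s$. Substituting $s=9W(t)$ on each linear piece of $W$ gives
$$\mathcal J=\mathcal J_0-\tfrac53I+R_1-R_2-R_3,$$
where
$$\mathcal J_0=\tfrac{10}3\log\tfrac{22}5-\tfrac53\log\tfrac{11}5-2\log\tfrac43-\log\tfrac32-\tfrac52\log\tfrac76-\tfrac43\log\tfrac87>2.08033,$$
$$R_1=\int_3^{3.375}c(s)\Big(\frac7{3s}-\frac1{9-s}\Big)ds,\qquad R_2=\int_{3.375}^{3.6}c(s)\Big(\frac2{4.5-s}-\frac4{3s}\Big)ds,$$
$$R_3=\frac53\int_{3.6}^{4.4}c(s)\Big(\frac1{5.4-s}-\frac1s\Big)ds.$$

The part of $I$ over $[1/8,1/3]$ is the constant $\overline c<0.363084$ of [BJS]. On $[1/9,1/8]$ the integrand is convex, with endpoint values below $5.17212$ and $4.43894$. Hence $I<0.42983$ and $\frac53I<0.71639$.

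The integrand defining $c$ is concave. The midpoint rule with step $0.1$ therefore gives these upper bounds.

| $s$ | 3.4 | 3.5 | 3.6 | 3.7 | 3.8 | 3.9 | 4.0 | 4.1 | 4.2 | 4.3 | 4.4 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $10^4c(s)\le$ | 316 | 468 | 640 | 829 | 1032 | 1248 | 1474 | 1710 | 1953 | 2202 | 2457 |

The integrands of $R_2$ and $R_3$ are products of positive increasing convex functions, so the trapezoid rule overestimates their integrals. On $[3.375,3.4]$ we use the value at $3.4$. This gives
$$R_2<0.0169,\qquad R_3<0.1071.$$
The trapezoid rule also gives $c(3.2)>0.0086$. The second factor in $R_1$ exceeds $1/2$, so $R_1>0.175\cdot0.0086/2>0.0007$. Altogether
$$\mathcal J>2.08033-0.71639+0.0007-0.0169-0.1071=1.24064.$$
Thus $D_1(N)>2.481\,H_N$ for large $N$, which proves part 1.

### Removing the balanced semiprimes

The difference $D_1(N)-D_{0.69}(N)$ counts the $n\in\mathcal B$ with $N-n$ prime. By the prime number theorem,
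$$|\mathcal B|\sim\frac N{\log N}\int_{69/169}^{1/2}\frac{dt}{t(1-t)}=\log\Big(\frac{100}{69}\Big)\frac N{\log N}.$$
By (21), this difference is at most $(\frac{20}3\log\frac{100}{69}+o(1))H_N$, which is below $2.474\,H_N$ for large $N$. Hence $D_{0.69}(N)>0.007\,H_N$, which proves part 2. ∎
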